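\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\usepackage{hyperref}

\newtheorem{defn}{Definition}[section]
\newtheorem{lemma}[defn]{Lemma}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{theo}[defn]{Theorem}
\newtheorem{coro}[defn]{Corollary}
\newtheorem{rk}[defn]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Div}{div}

\title[Conical blow-up profiles beyond the Lepin exponent]{Conical blow-up profiles of the semilinear heat equation beyond the Lepin exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct positive backward self-similar solutions of $u_t=\Delta u+u^p$ on $\RR^n$ which blow up at a single point and are not radial, for exponents above the Lepin exponent. For $p$ close to $1$ the construction is uniform in the dimension, and a positive decaying profile then exists if and only if $p>(n+2)/(n-2)$. A second family gives examples above the Lepin exponent in every dimension $n\geq15$.
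\end{abstract}

\maketitle

\section{Introduction}

The semilinear heat equation $u_t=\Delta u+u^p$ on $\RR^n$, with $p>1$, is the simplest parabolic equation whose solutions develop singularities in finite time. As for geometric flows, these singularities are studied through the solutions that are invariant under scaling. Put $m:=2/(p-1)$. The function $u(x,t)=(-t)^{-m/2}w(x/\sqrt{-t})$ is a solution for $t<0$ exactly when
\begin{equation}\label{eq-profile}
\Delta w-\frac12\,x\cdot\nabla w-\frac m2\,w+w^p=0\quad\text{on }\RR^n.
\end{equation}
A positive bounded solution of (\ref{eq-profile}) is called a \textit{profile}. There is always a constant profile, for which $u$ blows up everywhere. We are interested in the opposite behaviour.

\begin{defn}
A profile $w$ is conical if there is a smooth positive function $A$ on $\mathbb{S}^{n-1}$ such that
\[
w(x)=|x|^{-m}\left(A(x/|x|)+O(|x|^{-2})\right)\quad\text{as }|x|\to+\infty.
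\]
\end{defn}

The solution attached to a conical profile blows up at the origin only. Elsewhere it converges to the homogeneous function $|x|^{-m}A(x/|x|)$.

What is known about existence depends on the position of $p$ relative to the Sobolev and Lepin exponents
\[
p_S:=1+\frac{4}{n-2},\qquad p_L:=1+\frac{6}{n-10},
\]
which are taken to be infinite for $n\leq2$ and $n\leq10$ respectively.
\begin{itemize}
\item If $p\leq p_S$, every profile is constant. This theorem of Giga and Kohn \cite{GK} needs no symmetry.
\item If $p_S<p<p_L$, there is a radial profile tending to zero at infinity: see Troy \cite{Tro}, Budd and Qi \cite{BQ} and Lepin \cite{Lep1,Lep2}. The stability of such solutions is studied in \cite{CRS}.
\item If $n\geq12$ and $p>1+7/(n-11)$, every radial profile is constant, by Mizoguchi \cite{Miz1}. For the whole range $p>p_L$, see \cite{Miz2} and the discussion in \cite{PQ}.
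\end{itemize}

The question addressed here is whether the Lepin exponent, like the Sobolev exponent, remains a threshold without radial symmetry. Some decay must be required, since a profile on $\RR^k$ is also a profile on $\RR^k\times\RR^{n-k}$. Such cylindrical profiles are the ones behind the anisotropic blow-up of Merle, Rapha\"el and Szeftel \cite{MRS}. To our knowledge, no profile tending to zero at infinity was known for any $p\geq p_L$. We show that the answer is negative.

\begin{theo}\label{theo-A}
For each integer $j\geq1$ there is $p_j>1$ with the following property. If
\[
1<p<p_j\qquad\text{and}\qquad n\geq\frac{4}{p-1}+2j+3,
\]
then (\ref{eq-profile}) has $j$ nonradial conical profiles, no two of which differ by an orthogonal transformation.
\end{theo}

The number $p_j$ does not depend on $n$. In particular, for large $n$, every exponent in $[p_L,p_1)$ is covered. For $p<p_1$ the existence problem is thereby settled in all dimensions.

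\begin{coro}\label{coro-sharp}
Let $1<p<p_1$ and $n\geq1$. Then (\ref{eq-profile}) has a positive solution tending to zero at infinity if and only if $p>p_S$.
\end{coro}

Our second result reaches explicit dimensions.

\begin{theo}\label{theo-B}
Let $k\geq4$ and $n\geq k+2$ be integers. There is $\delta>0$ such that (\ref{eq-profile}) has a nonradial conical profile whenever
\[
\frac{k+3}{k-1}<p<\frac{k+3}{k-1}+\delta.
\]
In particular, in every dimension $n\geq15$, conical profiles exist for an open interval of exponents larger than $p_L$.
\end{theo}

\begin{rk}
\begin{itemize}
\item All these profiles are invariant under a group $O(k)\times O(n-k)$.
\item We do not cover the whole range $p\geq p_L$. The number $p_1$ comes from a compactness argument and is not explicit. Above the Lepin exponent, the dimensions $11\leq n\leq14$ and the large values of $p$ are left open.
\end{itemize}
\end{rk}

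Let us describe the argument. Write $x=(y,z)\in\RR^k\times\RR^{n-k}$, with $k$ slightly larger than $2m+1$, and divide $w$ by the singular solution of (\ref{eq-profile}) proportional to $|y|^{-m}$. The quotient solves an equation in the two variables $(|y|,|z|)$, in which $n$ appears only through a drift term. We look for a solution concentrated near the zero of this drift. Away from that point the nonlinearity has the sign required by the maximum principle, so the estimates do not depend on $n$. We solve the problem on bounded domains, and pass to the limit with a sharp decay estimate which does not depend on the domain.

Several ingredients come from earlier work.
\begin{itemize}
\item The finite dimensional reduction goes back to Floer and Weinstein \cite{FW}. Concentration on spheres is studied in \cite{AMN}, and concentration on submanifolds near higher critical exponents in \cite{DMP,GMP}. As in \cite{PWY}, we compute the Lagrange multipliers by local Pohozaev identities.
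\item The limit problem in theorem \ref{theo-A} is the logarithmic Schr\"odinger equation. See \cite{BM,DMS} for its Gaussian solution, and \cite{WZ} for its appearance as $p\to1$. The limit problem in theorem \ref{theo-B} is posed on the hyperbolic plane. The link between cylindrical symmetry and hyperbolic geometry is used in \cite{MS}.
\item In section \ref{sec-asy} we apply the maximum principle on an exhaustion, with a power of a weight corrected by a term of lower order. Barriers of this kind are used by Deruelle \cite[Section 2.3]{Der} for the weighted Laplacian of an expanding Ricci soliton.
\end{itemize}

The paper is arranged as follows. Section \ref{sec-eq} derives the reduced equation and studies its two limits. Section \ref{sec-asy} proves the decay estimate (proposition \ref{prop-decay}) and the resulting compactness statement (corollary \ref{coro-compact}). Section \ref{sec-exi} solves the reduced equation modulo two multipliers (proposition \ref{prop-proj}), computes them (propositions \ref{prop-mult-A} and \ref{prop-mult-B}) and proves the results above.

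\section{Profile equations and model solutions}\label{sec-eq}

\subsection{Algebraic identities}

Let $n=k+d$ with $k\geq4$ and $d\geq2$. For $x=(y,z)\in\RR^k\times\RR^d$, put $r:=|y|$ and $s:=|z|$. A function or a set is \textit{invariant} if it is preserved by $O(k)\times O(d)$. Define
\[
\eps:=p-1,\qquad \gamma:=k-1-2m,\qquad L:=m(m+\gamma-1),\qquad h:=(\eps L)^{-1/2}.
\]
We assume throughout that $\gamma>0$ and $\eps\leq3/2$. Then $m>1$ and
\begin{equation}\label{eq-h}
h^2=\frac{1}{2(m+\gamma-1)},\qquad h^2\gamma\leq\frac12.
\end{equation}
On $\{y\neq0\}$ we consider
\[
\Psi:=L^{1/\eps}r^{-m},\qquad \varrho:=\frac{r}{\sqrt{1+|x|^2}},\qquad D:=\Delta-\frac{2m}{r}\partial_r-\frac12x\cdot\nabla,\qquad P:=h^2r^2D.
\]
On invariant functions,
\[
D=\partial_r^2+\partial_s^2+\beta_1\partial_r+\beta_2\partial_s,\qquad
\beta_1(r):=\frac{a_0^2-r^2}{2r},\qquad\beta_2(s):=\frac{b_0^2-s^2}{2s},
\]
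where $a_0:=\sqrt{2\gamma}$ and $b_0:=\sqrt{2(d-1)}$. Finally, let
\[
g(v):=\frac{v_+^p-v}{\eps},\qquad G(v):=\int_0^vg.
\]

\begin{lemma}\label{lem-id}
\begin{enumerate}
\item A function $w=\Psi v\geq0$ solves (\ref{eq-profile}) on an open subset of $\{y\neq0\}$ if and only if
\begin{equation}\label{eq-v}
Pv+g(v)=0.
\end{equation}
\item For $\sigma>0$,
\begin{equation}\label{eq-barrier}
r^2D\varrho^\sigma=\left(\sigma(\sigma+\gamma-1)-E_\sigma\varrho^2\right)\varrho^\sigma,
\end{equation}
where $E_\sigma$ is a bounded function with $E_\sigma\geq\sigma$.
\item The function $g$ is $C^1$, $g(0)=0$, and $g'\leq-1/2$ on $(-\infty,e^{-2}]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $L=m(k-2-m)$, we have $\Delta\Psi=-Lr^{-2}\Psi=-\Psi^p$. Also $x\cdot\nabla\Psi=-m\Psi$. Hence (\ref{eq-profile}) reads
\begin{equation}\label{eq-v-bis}
r^2Dv+L(v^p-v)=0,
\end{equation}
which is (\ref{eq-v}) because $h^2L=1/\eps$.

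For (2), put $N:=1+|x|^2$. Then
\begin{align*}
Dr^\sigma&=\left(\frac{\sigma(\sigma+\gamma-1)}{r^2}-\frac\sigma2\right)r^\sigma,\\
DN^{-\sigma/2}&=\frac{\sigma}{N}\left(\frac{|x|^2}{2}-(\gamma+d+1)+(\sigma+2)\frac{|x|^2}{N}\right)N^{-\sigma/2},
\end{align*}
and $2\nabla r^\sigma\cdot\nabla N^{-\sigma/2}=-2\sigma^2N^{-1}\varrho^\sigma$. This gives (\ref{eq-barrier}) with
\[
E_\sigma=\sigma\left(\gamma+d+\frac32+2\sigma-(\sigma+2)\frac{|x|^2}{N}\right)\geq\sigma.
\]

For (3), if $v\leq e^{-2}$ then $\eps g'(v)\leq(1+\eps)e^{-2\eps}-1\leq e^{-\eps}-1\leq-\eps/2$. The last inequality holds on $[0,3/2]$ by convexity.
\end{proof}

\subsection{The two limit problems}\label{sec-regimes}

Given a \textit{centre} $\xi=(a,b)\in(0,+\infty)^2$, we use the coordinates
\[
X:=\frac{1}{ha}(r-a,s-b),\qquad\omega:=\frac ra=1+hX_1.
\]
Functions of $X$ are identified with invariant functions. With $\beta=(\beta_1,\beta_2)$,
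\begin{equation}\label{eq-P}
P=\omega^2\left(\Delta_X+ha\,\beta\cdot\nabla_X\right).
\end{equation}
We work in one of the following two regimes.

\medskip
\noindent\textbf{Regime (A).} A number $\Gamma\geq2$ is fixed, $\gamma\in[1,\Gamma]$, $d\geq2$ is arbitrary, and $\eps\to0$. The centre ranges over the square
\[
|a-a_0|\leq\frac12,\qquad|b-b_0|\leq\frac12.
\]
Here $h\to h_0:=0$, and we put $g_0(v):=v\log v$. Since $a_0,b_0\geq\sqrt2$, the field $\beta$ and its first derivatives are bounded on $\{|r-a|\leq1/4,\ |s-b|\leq1/4\}$, independently of $d$.

\medskip
\noindent\textbf{Regime (B).} The integers $k\geq4$ and $d\geq2$ are fixed, and $\gamma\to0^+$. The centre is
\[
a=\lambda\sqrt\gamma,\quad b=b_0+\mu a,\qquad (\lambda,\mu)\in[\lambda_*/2,2\lambda_*]\times[-1,1],
\]
where $\lambda_*>0$ depends only on $k$ and is defined after lemma \ref{lem-int}. Here $m\to m_0:=(k-1)/2$ and $h\to h_0:=(k-3)^{-1/2}$. We denote by $g_0$ the function $g$ for $\eps=2/m_0$.

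\medskip
In either regime, a statement holds \textit{eventually} if it holds once $\eps$, respectively $\gamma$, is small enough. Such thresholds, the symbols $o(\cdot)$ and the constants $C$ of section \ref{sec-exi} are uniform in all the remaining parameters, including the centre.

Put $\omega_0:=1+h_0X_1$ and $S:=\{X\in\RR^2:\omega_0>0\}$. With the metric $\omega_0^{-2}dX^2$, the surface $S$ is the Euclidean plane in regime (A) and a hyperbolic plane in regime (B). In both regimes $ha\beta\to0$ locally uniformly on $S$, so the coefficients of $P$ converge locally uniformly to those of $\omega_0^2\Delta_X$. Moreover $g\to g_0$ locally uniformly on $[0,+\infty)$, and $g'\to g_0'$ locally uniformly on $(0,+\infty)$. The limit equation is therefore
\begin{equation}\label{eq-model}
\omega_0^2\Delta_XQ+g_0(Q)=0\quad\text{on }S.
\end{equation}

In regime (A) it is solved by
\[
Q:=e^{1-|X|^2/4}.
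\]
In regime (B) we also use the coordinates
\[
Y:=(1+hX_1,hX_2)=\frac1a(r,s-b),\qquad q:=\frac{2Y_1}{1+|Y|^2},
\]
with $h=h_0$ when we speak of the limit problem. The operator $\Delta_H:=Y_1^2\Delta_Y$ satisfies
\begin{equation}\label{eq-q}
\Delta_Hq^\sigma=\sigma(\sigma-1)q^\sigma-\sigma(\sigma+1)q^{\sigma+2}.
\end{equation}
Equation (\ref{eq-model}) reads $\Delta_HQ+m_0(m_0-1)(Q^{1+2/m_0}-Q)=0$, so it is solved by
\[
Q:=\left(\frac{m_0+1}{m_0-1}\right)^{m_0/2}q^{m_0}.
\]
In both regimes $Q$ is even in $X_2$, exceeds $1$ at $X=0$, and tends to zero at infinity in $S$.

Let
\[
T_1:=(1+hX_1)\partial_{X_1}+hX_2\partial_{X_2},\qquad T_2:=\partial_{X_2},
\]
and let $T_i^0$ be the same fields with $h=h_0$. The latter are Killing fields of $S$. Hence the functions $T_i^0Q$ lie in the kernel of
\[
\mathcal L:=\omega_0^2\Delta_X+g_0'(Q).
\]
Fix a smooth function $\zeta\geq0$, $\zeta\not\equiv0$, even in $X_2$ and compactly supported in $\{Q>1\}$. Define
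\[
Z_i:=\zeta\,T_i^0Q,\qquad\langle\phi,\psi\rangle:=\int_S\phi\psi\,\omega_0^{-2}dX.
\]
By parity, $\langle Z_j,T_i^0Q\rangle=M_i\delta_{ij}$ with $M_i>0$.

\begin{lemma}\label{lem-kernel}
Let $\phi$ be a bounded solution of $\mathcal L\phi=c_1Z_1+c_2Z_2$ on $S$ such that $\langle\phi,Z_1\rangle=\langle\phi,Z_2\rangle=0$. Then $c_1=c_2=0$ and $\phi=0$.
\end{lemma}

\begin{proof}
In regime (A), $T_i^0Q$ is a Schwartz function. In regime (B), $T_i^0Q$ and its hyperbolic gradient are $O(q^{m_0})$. This is integrable on $S$, because $1/q$ is the hyperbolic cosine of the distance to $Y=(1,0)$ for the metric $Y_1^{-2}dY^2$, and $m_0>1$. In both cases we may test the equation against $T_i^0Q$ times a cutoff function, and then remove the cutoff. This gives $c_iM_i=0$. It remains to show that the bounded kernel of $\mathcal L$ is two dimensional. It is then spanned by the $T_i^0Q$, and the orthogonality conditions give $\phi=0$.

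In regime (A), $\mathcal L=\Delta+2-|X|^2/4$. The Hermite functions of degree $l$ are eigenfunctions of $-\Delta+|X|^2/4$ with eigenvalue $l+1$. Hence the Hermite expansion of the tempered distribution $\phi$ contains only the two functions of degree one.

In regime (B), the equation is
\[
\Delta_H\phi-m_0(m_0-1)\phi+(m_0+1)(m_0+2)q^2\phi=0.
\]
By stereographic projection, $q^2(Y_1^{-2}dY^2+g_{\mathbb S^{k-1}})$ is the round metric on the complement of a great circle in $\mathbb S^{k+1}$, and $q$ is the sine of the distance to this circle. The covariance of the conformal Laplacian gives
\[
\left(\Delta_H-m_0(m_0-1)\right)(q^{m_0}\psi)=q^{m_0+2}\left(\Delta_{\mathbb S^{k+1}}-m_0(m_0+1)\right)\psi
\]
for functions $\psi$ of $Y$. So $\psi:=q^{-m_0}\phi$ satisfies $\Delta_{\mathbb S^{k+1}}\psi+(k+1)\psi=0$ off the circle. The circle has codimension $k$, and $\psi=O(q^{-m_0})$ with $m_0<k-2$, so the singularity is removable. Thus $\psi$ is the restriction of an $O(k)$-invariant linear function on $\RR^k\times\RR^2$. These functions form a space of dimension two.
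\end{proof}

\begin{lemma}\label{lem-int}
In regime (B), the integrals over $\{Y_1>0\}$
\[
I_1:=\int\frac{\partial_{Y_1}Q}{Y_1}\,(Y\cdot\nabla_YQ)\,dY,\qquad
I_2:=\int\left(\frac{Y_1}{2}\partial_{Y_1}Q+Y_2\partial_{Y_2}Q\right)(Y\cdot\nabla_YQ)\,dY
\]
are finite and positive.
\end{lemma}

\begin{proof}
Write $Y=e^\tau(\sin\varphi,\cos\varphi)$ with $\varphi\in(0,\pi)$. Then $q=\sin\varphi/\cosh\tau$, so $Q$ is even in $\tau$, and
\begin{align*}
Y\cdot\nabla_YQ&=-m_0Q\tanh\tau,\\
Y_1\partial_{Y_1}Q&=m_0Q\,(\cos^2\varphi-\sin^2\varphi\tanh\tau),\\
Y_2\partial_{Y_2}Q&=-m_0Q\cos^2\varphi\,(1+\tanh\tau).
\end{align*}
All the integrals converge absolutely since $m_0\geq3/2$. Discarding the terms which are odd in $\tau$, we find
\begin{align*}
I_1&=m_0^2\int Q^2\tanh^2\tau\,d\tau d\varphi,\\
2I_2&=m_0^2\int Q^2\left((1+\cos^2\varphi)\tanh^2\tau\cosh2\tau+\cos^2\varphi\tanh\tau\sinh2\tau\right)d\tau d\varphi.\qedhere
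\end{align*}
\end{proof}

We set $\lambda_*:=(I_1/I_2)^{1/2}$.

\section{Asymptotic estimates}\label{sec-asy}

In this section $k$, $d$ and $p$ are fixed, and constants may depend on them.

\subsection{The decay rate on bounded domains}

The next estimate controls $w=\Psi v$ both along the singular set of $\Psi$ and at infinity.

\begin{prop}\label{prop-decay}
Let $K\subset\{y\neq0\}$ be compact and let $\Lambda>0$. There is a constant $C$ with the following property. Let $\Omega$ be a bounded open set with $\overline\Omega\subset\{y\neq0\}$, and let $v\in C^2(\Omega)\cap C(\overline\Omega)$ be a solution of (\ref{eq-v}) such that
\begin{equation}\label{eq-hyp}
v=0\ \text{ on }\partial\Omega,\qquad0\leq v\leq\Lambda\ \text{ on }\Omega,\qquad v\leq e^{-2}\ \text{ on }\Omega\setminus K.
\end{equation}
Then $v\leq C\varrho^m$ on $\Omega$.
\end{prop}

\begin{proof}
We begin with a rough bound. By lemma \ref{lem-id} and (\ref{eq-h}), $Pv\geq v/2$ on $\Omega\setminus K$, while $P\varrho\leq\varrho/2$ everywhere. Choose $C_1$ with $C_1\varrho\geq\Lambda$ on $K$. A positive maximum of $v-C_1\varrho$ would lie in $\Omega\setminus K$, and there $P(v-C_1\varrho)>0$, which is impossible. Hence $v\leq C_1\varrho$.

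By (\ref{eq-v-bis}), $v$ is annihilated by the linear operator $\mathcal A:=r^2D-L+Lv^\eps$. Let
\[
\sigma:=m+\frac\eps2,\qquad B:=\varrho^m-\varrho^\sigma>0,\qquad c:=\sigma(\sigma+\gamma-1)-L>0.
\]
Since $L=m(m+\gamma-1)$, identity (\ref{eq-barrier}) and the rough bound give
\[
\mathcal AB\leq-\left(c-E_\sigma\varrho^2-LC_1^\eps\varrho^{\eps/2}\right)\varrho^\sigma.
\]
So there is $\varrho_0\in(0,1)$, independent of $\Omega$ and $v$, such that $\mathcal AB<0$ on $\Omega\cap\{\varrho<\varrho_0\}$.

Suppose that $v/B$ has a positive local maximum $\kappa$ at a point of this open set. At that point $v-\kappa B$ has a local maximum equal to zero, so $\mathcal A(v-\kappa B)\leq0$. But $\mathcal A(v-\kappa B)=-\kappa\mathcal AB>0$. Therefore $v/B\leq\Lambda/(\varrho_0^m-\varrho_0^\sigma)$ on $\Omega\cap\{\varrho<\varrho_0\}$. On the rest of $\Omega$ the estimate is trivial.
\end{proof}

\subsection{Convergence to a conical profile}

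\begin{coro}\label{coro-compact}
Let $K\subset\{y\neq0,\ z\neq0\}$ be compact and let $\Lambda>0$. Let $(\Omega_i)_i$ be an exhaustion of $\{y\neq0\}$ by relatively compact invariant domains. Assume that each $\Omega_i$ carries an invariant solution $v_i$ of (\ref{eq-v}) satisfying (\ref{eq-hyp}) and $\sup v_i\geq1$. Then a subsequence of $(\Psi v_i)_i$ converges on $\{y\neq0\}$ to an invariant conical profile which is not radial.
\end{coro}

\begin{proof}
By elliptic estimates, a subsequence of $(v_i)_i$ converges in $C^2_{loc}(\{y\neq0\})$ to a solution $v\geq0$ of (\ref{eq-v}). We have $v(x_0)\geq1$ for some $x_0\in K$, and $v\leq e^{-2}$ off $K$. By proposition \ref{prop-decay}, $w:=\Psi v$ satisfies
\[
0\leq w\leq C(1+|x|^2)^{-m/2}.
\]
A bounded solution extends across $\{y=0\}$, which has codimension $k\geq4$. So $w$ solves (\ref{eq-profile}) on $\RR^n$. It is positive by the strong maximum principle, hence smooth.

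If $w$ were radial, then $v$ would be a constant multiple of $r^m$ on the sphere $\{|x|=|x_0|\}$. It would thus be at least $1$ at the points of this sphere where $z=0$. These points are not in $K$, a contradiction.

Finally, $u(x,t):=(-t)^{-m/2}w(x/\sqrt{-t})$ satisfies $0<u\leq C(|x|^2-t)^{-m/2}$. By interior parabolic estimates, $u$ extends as a classical solution up to $t=0$ on $\{x\neq0\}$. It is positive there by the strong maximum principle, hence smooth. For $|\theta|=1$ and $R\to+\infty$,
\[
R^mw(R\theta)=u(\theta,-R^{-2})=u(\theta,0)+O(R^{-2}).
\]
So $w$ is conical, with $A:=u(\cdot,0)$.
\end{proof}

\section{A priori estimates and existence theorems}\label{sec-exi}

We now work in regime (A) or (B). Put $r_*:=1/2$ in regime (A) and $r_*:=\gamma^{10}$ in regime (B). Throughout, $\Omega$ is a smooth bounded invariant domain with
\[
\{r_*\leq r\leq a_0+2,\ |s-b_0|\leq1\}\subset\Omega,\qquad\overline\Omega\subset\{y\neq0\}.
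\]
Unless otherwise stated, all estimates are uniform in $\Omega$. We write $\|\cdot\|$ for the supremum norm on $\Omega$.

Let $\chi_R:=\chi(\operatorname{dist}_S(0,\cdot)/R)$, where $\chi:\RR\to[0,1]$ is smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,+\infty)$. For fixed $R$, the quantity $\|P(\chi_RQ)+g(\chi_RQ)\|$ converges to
\[
\sup_S\left|\omega_0^2\Delta_X(\chi_RQ)+g_0(\chi_RQ)\right|,
\]
and this tends to $0$ as $R\to+\infty$. We let $R$ tend to infinity sufficiently slowly, as a function of $\eps$ in regime (A) and of $\gamma$ in regime (B). Then $v_0:=\chi_RQ$ is a smooth invariant function with compact support in $\Omega\cap\{z\neq0\}$, and
\[
\mathcal E:=Pv_0+g(v_0)\quad\text{satisfies}\quad\|\mathcal E\|=o(1).
\]
The compact set $\mathcal C:=\{X\in S:Q(X)\geq e^{-3}\}$ is called the \textit{core}. It contains $\supp\zeta$, and $v_0\leq e^{-3}$ outside it.

\begin{lemma}\label{lem-lin}
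There are $\eta\in(0,e^{-3})$ and $C>0$ such that the following holds eventually. Let $v_1,v_2$ be continuous invariant functions with $\|v_l-v_0\|\leq\eta$ for $l=1,2$, and let
\[
V:=\int_0^1g'(\tau v_1+(1-\tau)v_2)\,d\tau.
\]
If $\phi\in C^2(\overline\Omega)$ is invariant, $c\in\RR^2$, and
\[
P\phi+V\phi=f+c_1Z_1+c_2Z_2,\qquad\phi|_{\partial\Omega}=0,\qquad\langle\phi,Z_1\rangle=\langle\phi,Z_2\rangle=0,
\]
then $\|\phi\|+|c|\leq C\|f\|$.
\end{lemma}

\begin{proof}
Outside the core, $v_l\leq2e^{-3}<e^{-2}$, so $V\leq-1/2$ by lemma \ref{lem-id}. The functions $Z_i$ vanish there. The maximum principle gives
\begin{equation}\label{eq-max}
\|\phi\|\leq\max\Big\{\sup_{\mathcal C}|\phi|,\,2\|f\|\Big\}.
\end{equation}
If the lemma is false, there is a sequence of data, running to the limit of the regime, along which $\eta\to0$, $\|f\|\to0$ and $\|\phi\|+|c|=1$. Then $V\to g_0'(Q)$ locally uniformly on $S$. By (\ref{eq-P}) and interior estimates in the two variables $X$, a subsequence of the pairs $(\phi,c)$ converges in $C^1_{loc}(S)\times\RR^2$. The limit satisfies the hypotheses of lemma \ref{lem-kernel}, so it vanishes. Thus $c\to0$ and $\sup_{\mathcal C}|\phi|\to0$. By (\ref{eq-max}), $\|\phi\|\to0$, a contradiction.
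\end{proof}

In regime (A) the derivative $g'$ is not uniformly bounded near $0$. For this reason we use a continuity method, which needs no quantitative control of $g'$ beyond lemma \ref{lem-lin}.

\begin{prop}\label{prop-proj}
Eventually, for every centre $\xi$ there is a unique pair $(v,c)$, with $v\in C^2(\overline\Omega)$ invariant, $c\in\RR^2$ and $\|v-v_0\|\leq\eta$, such that
\begin{equation}\label{eq-proj}
Pv+g(v)=c_1Z_1+c_2Z_2,\qquad v|_{\partial\Omega}=0,\qquad\langle v-v_0,Z_i\rangle=0\quad(i=1,2).
\end{equation}
The vector $c$ depends continuously on $\xi$. Moreover $v\geq0$, $v\leq e^{-2}$ outside the core, $\|v-v_0\|+|c|=o(1)$, and $v\to Q$ in $C^1_{loc}(S)$.
\end{prop}

\begin{proof}
For $\tau\in[0,1]$, consider (\ref{eq-proj}) with $(1-\tau)\mathcal E$ added to the right hand side of the equation. For $\tau=0$ it is solved by $(v_0,0)$. If $(v,c)$ is a solution with $\|v-v_0\|\leq\eta$, then lemma \ref{lem-lin} applies to $\phi=v-v_0$ and $f=-\tau\mathcal E$. Eventually it gives
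\begin{equation}\label{eq-apriori}
\|v-v_0\|+|c|\leq C\|\mathcal E\|\leq\eta/2.
\end{equation}

Fix all the parameters, including $\Omega$, and let $\alpha:=\min\{\eps,1\}/2$. Let $J$ be the set of $\tau$ for which a solution with $\|v-v_0\|\leq\eta$ exists. Such solutions are bounded in $C^{2,\alpha}(\overline\Omega)$ by elliptic estimates, so $J$ is closed. The map $v\mapsto g(v)$ is $C^1$ from $C^{2,\alpha}$ to $C^{0,\alpha}$. On invariant functions vanishing on $\partial\Omega$, the linearization
\[
(\phi,c)\mapsto\left(P\phi+g'(v)\phi-c_1Z_1-c_2Z_2,\ \langle\phi,Z_1\rangle,\ \langle\phi,Z_2\rangle\right)
\]
is a compact perturbation of the isomorphism $(\phi,c)\mapsto(P\phi,c)$. It is injective by lemma \ref{lem-lin}, hence invertible. By the implicit function theorem and (\ref{eq-apriori}), $J$ is open. Therefore $1\in J$.

Uniqueness follows from lemma \ref{lem-lin} applied to the difference of two solutions. The data of (\ref{eq-proj}) depend continuously on $\xi$, so uniqueness and the $C^{2,\alpha}$ bound give the continuity of $c$.

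On $\supp\zeta$ we have $v\geq Q-\eta>0$. At a negative minimum of $v$ elsewhere, we would have $Pv\geq0$ and $g(v)>0$, contradicting (\ref{eq-proj}). So $v\geq0$. The remaining assertions follow from (\ref{eq-apriori}) and interior estimates in the variables $X$.
\end{proof}

From now on $(v,c)$ is the solution given by proposition \ref{prop-proj}. The next identity expresses $c$ in terms of the drift.

\begin{lemma}\label{lem-poh}
Let $\mathcal D$ be a disc or a rectangle in the variables $X$ which contains $\supp\zeta$ and whose closure lies in $\Omega\cap\{z\neq0\}$. Let $\nu$ be its outer normal. Then, with $\nabla=\nabla_X$,
\begin{multline}\label{eq-poh}
M_ic_i+o(|c|)=ha\int_{\mathcal D}(\beta\cdot\nabla v)\,T_iv\,dX\\
+\int_{\partial\mathcal D}\left(T_iv\,\partial_\nu v+\Big(\frac{G(v)}{\omega^2}-\frac{|\nabla v|^2}{2}\Big)T_i\cdot\nu\right).
\end{multline}
\end{lemma}

\begin{proof}
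The fields $T_i$ are conformal in the plane and satisfy $\Div(\omega^{-2}T_i)=0$. Hence
\[
\Delta_Xv\,T_iv=\Div\Big(T_iv\,\nabla v-\frac{|\nabla v|^2}{2}T_i\Big),\qquad
\frac{g(v)}{\omega^2}\,T_iv=\Div\Big(\frac{G(v)}{\omega^2}T_i\Big).
\]
Multiply (\ref{eq-proj}) by $\omega^{-2}T_iv$, use (\ref{eq-P}) and integrate over $\mathcal D$. To conclude, note that $\int\omega^{-2}Z_jT_iv\,dX\to M_i\delta_{ij}$.
\end{proof}

\begin{prop}\label{prop-mult-A}
In regime (A), for $i=1,2$,
\[
\frac{M_ic_i}{h}=a\,\beta_i(\xi)\int_{\RR^2}(\partial_{X_1}Q)^2\,dX+o(1),
\]
where $\beta(\xi):=(\beta_1(a),\beta_2(b))$.
\end{prop}

\begin{proof}
Let $\ell:=h^{-1/2}$. On $\{|X|\leq2\ell\}$ we have $\omega=1+o(1)$ and $\beta=\beta(\xi)+O(h|X|)$. The annulus $\{5\leq|X|\leq2\ell\}$ lies outside the core, so $v\leq1$ and $Pv\geq v/2$ there. On the same annulus, $Pe^{\pm|X|/4}\leq\frac12e^{\pm|X|/4}$ eventually. The maximum principle gives
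\[
v\leq e^{(5-|X|)/4}+e^{(|X|-2\ell)/4}\quad\text{for }5\leq|X|\leq2\ell.
\]
Hence $v\leq Ce^{-|X|/4}$ for $|X|\leq\ell$. Since $|g(v)|\leq v|\log v|$ for $0\leq v\leq1$, we have $|g(v)|\leq C\sqrt v$ on the range of $v$, uniformly in $\eps$. Interior estimates then give
\[
|\nabla v|+|G(v)|\leq Ce^{-|X|/8}\quad\text{for }|X|\leq\ell-1.
\]
Apply lemma \ref{lem-poh} with $\mathcal D=\{|X|<\ell/2\}$, on which $T_i=\partial_{X_i}+o(1)$. The boundary term is $o(h)$. By dominated convergence and the radial symmetry of $Q$, the first term on the right of (\ref{eq-poh}) equals $ha\,\beta_i(\xi)\int(\partial_{X_1}Q)^2dX+o(h)$. In particular $|c|=O(h)$, and the result follows.
\end{proof}

In regime (B) the model solution decays only polynomially in $Y$, and a global barrier is needed.

\begin{lemma}\label{lem-decay-B}
In regime (B), eventually,
\[
v+Y_1|\nabla_Yv|\leq Cq^{5/4}\quad\text{on }\ \mathcal D:=\{2r_*\leq r\leq1/4,\ |s-b|\leq1/4\}.
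\]
\end{lemma}

\begin{proof}
Put $\sigma:=5/4$. In the original variables, $q=2ar/(a^2+r^2+(s-b)^2)$. Hence $|r\partial_r\log q|\leq1$. For $|s-b_0|\leq1$ we have $|\beta_2|\leq C(a+|s-b|)$, and so $|\beta_2\partial_s\log q|\leq C$. Together with (\ref{eq-q}), this gives
\[
r^2Dq^\sigma\leq\left(\frac{5}{16}+\sigma\gamma+Cr^2\right)q^\sigma\quad\text{for }|s-b_0|\leq1.
\]
Fix $r_0\in(0,1/2)$ so that, eventually, the bracket is at most $1/2$ for $r\leq2r_0$. Let
\[
\psi:=\chi(r/r_0)\,\chi(2|s-b_0|).
\]
On $\supp\nabla\psi$ the denominator of $q$ is bounded below, so $q^\sigma+|\partial_sq^\sigma|\leq Ca^\sigma r^\sigma$ there. Also $\partial_r\psi$ vanishes for $r\leq r_0$, and $\varrho$ is comparable to $r$ on $\supp\psi$. It follows that
\[
r^2D(\psi q^\sigma)\leq\frac12\psi q^\sigma+C_2a^\sigma\varrho^{\sigma+2}\quad\text{on }\{y\neq0\}.
\]
By (\ref{eq-barrier}), eventually $r^2D\varrho^\sigma\leq\frac12\varrho^\sigma-\varrho^{\sigma+2}$. Therefore
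\[
W:=\psi q^\sigma+C_2a^\sigma\varrho^\sigma\quad\text{satisfies}\quad r^2DW\leq\frac W2.
\]

Now $L\to m_0(m_0-1)\geq3/4$ and $\|v-v_0\|=o(1)$. So there is a fixed compact set $\mathcal C'\subset S$, containing the core, outside which eventually
\[
r^2Dv=L(1-v^\eps)v\geq\frac v2.
\]
On $\mathcal C'$ the function $v$ is bounded and $W$ is bounded below by a positive constant. The maximum principle gives $v\leq CW$ on $\Omega$.

On $\{r\leq1,\ |s-b|\leq1/2\}$ we have $a\varrho\leq ar\leq Cq$, so $v\leq Cq^\sigma$ on the intersection of this set with $\Omega$. On the same set $r|\beta|\leq C$, and $|g(v)|\leq Cv$. The gradient bound follows from interior estimates on discs of radius $r/2$ in the variables $(r,s)$, on which $q$ varies by a bounded factor.
\end{proof}

\begin{prop}\label{prop-mult-B}
In regime (B),
\[
\frac{M_1c_1}{h\gamma}=I_1-\lambda^2I_2+o(1),\qquad
\frac{M_2c_2}{h\gamma}=-\lambda^2\mu\int(\partial_{Y_2}Q)^2\,dY+o(1).
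\]
\end{prop}

\begin{proof}
Apply lemma \ref{lem-poh} on the rectangle $\mathcal D$ of lemma \ref{lem-decay-B}. We use the variables $Y$, in which $T_1=h\,Y\cdot\nabla_Y$ and $T_2=h\,\partial_{Y_2}$.

Since $|G(v)|\leq Cv^2$, the boundary integrand is bounded by
\[
C(1+|Y|)\,q^{5/2}\,Y_1^{-2}\leq CY_1^{1/2}(1+|Y|)^{-4}.
\]
The side $r=2r_*$ contributes $O((r_*/a)^{1/2})$. On the other three sides $|Y|$ is comparable to $1/a$, and they contribute $O(a^{5/2})$. Both quantities are $o(\gamma)$.

The first term on the right of (\ref{eq-poh}) equals $\int_{\mathcal D}(a\beta\cdot\nabla_Yv)\,T_iv\,dY$. We have $s-b_0=a(\mu+Y_2)$, $\beta_2(b_0)=0$ and $\beta_2'(b_0)=-1$. Hence, locally uniformly in $Y$,
\[
\frac{a\beta}{\gamma}=\left(\frac{1}{Y_1}-\frac{\lambda^2Y_1}{2},\ -\lambda^2(\mu+Y_2)+o(1)\right),
\]
and $|a\beta|/\gamma\leq C(Y_1^{-1}+1+|Y|)$ on $\mathcal D$. By lemma \ref{lem-decay-B}, the integrand divided by $\gamma$ is bounded by
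\[
C\left(Y_1^{-1}+1+|Y|\right)Y_1^{1/2}(1+|Y|)^{-4},
\]
which is integrable on $\{Y_1>0\}$. By dominated convergence, we may replace $v$ by $Q$ and $\mathcal D$ by the half plane, at the cost of an error $o(\gamma)$. The terms which are odd in $Y_2$ drop out. What remains is $h\gamma(I_1-\lambda^2I_2)$ for $i=1$, and $-h\gamma\lambda^2\mu\int(\partial_{Y_2}Q)^2dY$ for $i=2$. In particular $|c|=O(\gamma)$, and the result follows.
\end{proof}

\begin{prop}\label{prop-main}
In either regime, eventually, (\ref{eq-profile}) has an invariant conical profile on $\RR^{k+d}$ which is not radial.
\end{prop}

\begin{proof}
In regime (A), $\beta_1(a)$ has opposite signs and modulus at least $1/4$ on the two sides $a=a_0\pm1/2$ of the square of centres. The same holds for $\beta_2(b)$ on the sides $b=b_0\pm1/2$. In regime (B), $I_1-\lambda^2I_2$ is positive at $\lambda=\lambda_*/2$ and negative at $\lambda=2\lambda_*$, and $-\lambda^2\mu$ has opposite signs at $\mu=\pm1$.

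By propositions \ref{prop-mult-A} and \ref{prop-mult-B}, the components of $c$ eventually have these same signs, for every $\Omega$. Fix $k$, $d$ and $p$ for which this is the case. By the Poincar\'e--Miranda theorem, for each $\Omega$ there is a centre at which $c=0$. The corresponding function $v$ solves (\ref{eq-v}).

Let $K\subset\RR^n$ be the union of the cores over all the centres. It is a compact subset of $\{y\neq0,\ z\neq0\}$, and it does not depend on $\Omega$. By proposition \ref{prop-proj}, $v$ satisfies (\ref{eq-hyp}) with $\Lambda=\max Q+1$, and $\sup v\geq\max Q-o(1)\geq1$. Let $\Omega$ run through an exhaustion of $\{y\neq0\}$ and apply corollary \ref{coro-compact}.
\end{proof}

The results of the introduction now follow.

\begin{proof}[Proof of theorem \ref{theo-A}]
Take regime (A) with $\Gamma=2j$, and choose $p_j$ so that proposition \ref{prop-main} holds for $\eps<p_j-1$. There are exactly $2j-1$ integers $k$ with $\gamma=k-1-2m\in[1,2j)$. Each of them satisfies $k+2<2m+2j+3\leq n$, so $d=n-k\geq2$. For each of them we obtain a nonradial conical profile $w_k$ which is invariant under $O(k)\times O(n-k)$.

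The Lie algebra of the stabilizer of $w_k$ in $O(n)$ contains $\mathfrak{so}(k)\oplus\mathfrak{so}(n-k)$, and it is not $\mathfrak{so}(n)$. The complement $\RR^k\otimes\RR^{n-k}$ is irreducible under $O(k)\times O(n-k)$, so this Lie algebra is exactly $\mathfrak{so}(k)\oplus\mathfrak{so}(n-k)$. Hence $w_k$ and $w_{k'}$ can differ by an orthogonal transformation only if $k'\in\{k,n-k\}$. This leaves at least $j$ distinct profiles.
\end{proof}

\begin{proof}[Proof of corollary \ref{coro-sharp}]
If $p\leq p_S$, every bounded solution of (\ref{eq-profile}) is constant by \cite{GK}. Suppose $p>p_S$. If $n\geq2m+5$, theorem \ref{theo-A} applies with $j=1$. Otherwise $n<3m+10$, which is the inequality $p<p_L$. A radial profile tending to zero at infinity then exists by \cite{Lep1,Lep2}.
\end{proof}

\begin{proof}[Proof of theorem \ref{theo-B}]
The number $\gamma=k-1-4/(p-1)$ is positive and tends to zero as $p$ decreases to $(k+3)/(k-1)$. The first assertion is therefore proposition \ref{prop-main} in regime (B), with $d=n-k$. For the second, take $k=4$ and note that $p_L\leq11/5<7/3$ when $n\geq15$.
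\end{proof}

\end{document}
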